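# Poincaré duality for transversally elliptic operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a compact Lie group $G$ act on a closed manifold $M$. We determine Atiyah's group $K_G^*(T_GM)$ of transversally elliptic symbols. The index class embeds it in the K-homology of $C(M)\rtimes G$, and the image is cut out by an explicit finiteness condition along the fixed sets of one-parameter subgroups. In particular, the indices of its twists determine a symbol up to torsion. The theorem extends to manifolds with boundary, and it gives the injectivity and the range of the index for every linear action. This was previously known for linear actions of abelian groups.

## 1. Introduction

Let $G$ be a compact Lie group, not necessarily connected, acting on a manifold $U$. Let $T_GU\subset T^*U$ be the set of covectors that annihilate the orbits. A transversally elliptic operator has a symbol class in $K^0_G(T_GU)$, and its index is a distribution on $G$ [A].

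The multiplicativity of Quillen's relative Chern character [PV1] was a step towards the cohomological formula for this index [PV2], which followed [BV]. Such formulas compute the index of a given symbol. They do not say what the group of symbols is, whether indices determine symbols, or which indices occur. Atiyah wrote in the introduction of [A] that "for the general case we give only a reduction process and one might hope for something explicit."

The best previous results known to me are the following.

* Atiyah and Singer [A] computed $K_G^*(T_GV)$ for linear actions of the circle, and found generators for linear actions of tori.
* De Concini, Procesi and Vergne [DPV] treated **linear actions of abelian groups**. They proved that the index is injective and that its range is a generalized Dahmen–Micchelli space. See also [P2].
* Julg [J] attached to a transversally elliptic operator its index class in $K^0(C(M)\rtimes G)$. Kasparov [K2] computed this class from the symbol, and obtained a duality between symbols and indices placed in suitable bivariant groups. When all stabilizers are finite, this is Poincaré duality for an orbifold. Otherwise the K-homology is uncountable, whereas Atiyah's group is countable.

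We answer the three questions for every compact group and every compact manifold.

### Statement of the results

Let $N$ be a compact $G$-manifold, possibly with boundary, and let $U$ be its interior. The index class defines a map
$$\alpha:K_G^i(T_GU)\longrightarrow K^i(C(N)\rtimes G),\qquad i\in\mathbb Z/2$$
(see §2.2). For an equivariant bundle $E$, the pairing $\langle\alpha(\sigma),E\rangle$ is the multiplicity of the trivial representation in the index of $\sigma\otimes E$.

For $\lambda\in\mathfrak g$, the *$\lambda$-weights* of a unitary representation are the eigenvalues of $-i\lambda$. A real representation on which $\lambda$ is invertible has a unique $\lambda$-invariant complex structure with positive weights, and we always use this structure. Let $Z=Z_\lambda$ be the centralizer of $\lambda$, and let $N^\lambda$ be the zero set of its vector field. The normal bundle $\nu$ of $N^\lambda$ is then complex, and $G/Z$ is a compact complex manifold. Composing the two Gysin maps gives
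$$I_\lambda:\ K_Z^*(N^\lambda)\xrightarrow{\ i_*\ }K_Z^*(N)=K_G^*(N\times G/Z)\xrightarrow{\ \mathrm{Ind}\ }K_G^*(N).$$
The group $K^*_Z(N^\lambda)$ is the direct sum of its $\lambda$-weight subgroups.

Throughout, $Y$ denotes a closed manifold with trivial action. A class $x\in K^*(C(N)\rtimes G)$ gives maps $\langle x,\cdot\rangle:K_G^*(N\times Y)\to K^*(Y)$. The parameter space $Y$ serves only to detect torsion.

**Definition.** A homomorphism $f:K_G^i(N)\to\mathbb Z$ has *finite type* if, for each $\lambda\in\mathfrak g$, the map $f\circ I_\lambda$ vanishes in all $\lambda$-weights outside a finite set. A K-homology class $x$ has *finite type* if the same holds for the maps $\langle x,\cdot\rangle$ on all $N\times Y$, with the finite set independent of $Y$.

**Theorem A.**

1. The map $\alpha$ is injective, and its image is exactly the set of classes of finite type.
2. The map $\sigma\mapsto\langle\alpha(\sigma),\cdot\rangle$ identifies $K_G^i(T_GU)/\text{torsion}$ with the group of homomorphisms $K_G^i(N)\to\mathbb Z$ of finite type.
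3. There are finitely generated abelian groups $Q_n^i$, $n\ge0$, with $K_G^i(N)\cong\bigoplus_nQ_n^i$. Put $D_n^i=\mathrm{Hom}(Q_n^i,\mathbb Z)\oplus\mathrm{Ext}(Q_n^{i+1},\mathbb Z)$. Then
$$K_G^i(T_GU)\cong\bigoplus_nD_n^i,\qquad K^i(C(N)\rtimes G)\cong\prod_nD_n^i,$$
and $\alpha$ is the inclusion of the sum in the product.

Thus the integrals of [BV, PV2], taken for all twists, are a complete set of invariants of a symbol modulo torsion. The torsion subgroup of $K^0_G(T_GU)$ is isomorphic to that of $K^1_G(N)$.

**Theorem B.** Let $V$ be a real representation of any compact Lie group $G$. Then $K_G^1(T_GV)=0$, and the index is injective on $K_G^0(T_GV)$. Its range consists of the homomorphisms $f:R(G)\to\mathbb Z$ such that, for each $\lambda$, the map
$$R(Z_\lambda)\to\mathbb Z,\qquad a\mapsto f\Big(\mathrm{Ind}\big(a\cdot\textstyle\sum_k(-1)^k\wedge^k(V/V^\lambda)^*\big)\Big)$$
vanishes in all but finitely many $\lambda$-weights.

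The proof filters the crossed products by ideals, called windows, which bound the weights of the stabilizers. We show that each window satisfies Poincaré duality.

The shape of the bounds comes from algebraic geometry: the noncommutative resolutions and semiorthogonal decompositions of Špenko and Van den Bergh [SV], and the windows of [HS]. A general semiorthogonal decomposition ordered by a norm is proved by Bu, Pădurariu and Toda [BPT]. Theorem 6 below is a topological counterpart of these decompositions, and Lemma 5 adapts their combinatorics. We do not use their results.

## 2. Preliminaries

Fix an embedding $G\subset U(n)$ and an invariant inner product on $\mathfrak u(n)$, and restrict it to all subalgebras. K-theory has compact supports, and $M$ is a closed $G$-manifold. We ignore signs that depend only on degrees. The universal coefficient theorem (UCT) and the Milnor sequence [RS] are applied only to separable type I algebras.

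### 2.1. Gysin maps

For a complex bundle $E$, put $\Lambda(E)=\sum(-1)^k\wedge^kE$. The Thom class $\tau_E$ restricts to $\Lambda(E^*)$ on the zero section. The isomorphism $E\otimes_{\mathbb R}\mathbb C\cong E\oplus\bar E$ is given on $E\oplus E$ by a matrix in the connected group $GL_2(\mathbb C)$. Hence
$$\mathrm{Bott}(E\otimes\mathbb C)(v+i\zeta)=\tau_E(v)\,\tau_{\bar E}(\zeta).\tag{1}$$
For $c\in R(Z)$, the class $\mathrm{Ind}\,c$ is the twisted Dolbeault index on $G/Z$. Write $[\,\cdot\,]^G$ for the multiplicity of the trivial representation. Frobenius reciprocity, applied to the Dolbeault complex, gives
$$[\mathrm{Ind}\,c]^G=[c\,\Lambda(\mathfrak g/\mathfrak z)]^Z.\tag{2}$$

The map $I_\lambda:K^*_Z(C^\lambda)\to K^*_G(C)$ is defined for every closed invariant $C\subset M$. Extend a class to a closed neighbourhood of $C^\lambda$ in $C$, multiply by $\tau_\nu$ supported in a sufficiently thin tube, and apply $\mathrm{Ind}$. This map commutes with restriction to smaller closed sets and with multiplication by $G$-equivariant classes.

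**Lemma 1.** Let $H\subset G$ be closed and $M=G\times_HX$. Then $K^*_{Z_\lambda}(M^\lambda)=\bigoplus_{\lambda'}K^*_{H\cap Z_{\lambda'}}(X^{\lambda'})$, where $\lambda'$ runs over the $H$-orbits in $\mathfrak h\cap\mathrm{Ad}(G)\lambda$. Under $K_G^*(M)=K_H^*(X)$, the map $I_\lambda$ for $G$ is the sum of the maps $I_{\lambda'}$ for $H$.

*Proof.* Let $O=\mathrm{Ad}(G)\lambda$. The map $I_\lambda$ is the Gysin map of
$$\{(x,\lambda'):\lambda'\in\mathfrak g_x\}\subset M\times O\to M.$$
This diagram is induced from the diagram of $H$-spaces
$$\{(x,\lambda'):\lambda'\in\mathfrak h_x\}\subset X\times(O\cap\mathfrak h)\subset X\times O\to X.$$
Here $O\cap\mathfrak h$ is a finite union of $H$-orbits and a complex submanifold of $O$. At $(x,\lambda')$, every normal space carries the complex structure defined by $\lambda'$. The claim follows from functoriality of Gysin maps. ∎

### 2.2. The index

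Let $\mathrm{ind}^G:K_G^*(T_GM\times Y)\to K^*(Y)$ be the families index on invariant sections. We use the following properties, proved in [A, Lectures 3–4] when $Y$ is a point and in [Ba] for families.

* **(I1)** The index of a class supported over an invariant open set does not depend on the closed manifold containing that set.
* **(I2)** Under $T_G(G\times_HX)=G\times_HT_HX$, one has $\mathrm{ind}^G=\mathrm{ind}^H$.
* **(I3)** If $\varepsilon$ is an equivariant elliptic symbol on another closed manifold, then $\mathrm{ind}^G(\sigma\odot\varepsilon)=\mathrm{ind}^G(\sigma\cdot\mathrm{index}\,\varepsilon)$.
* **(I4)** If $\sigma$ is a symbol on a closed invariant submanifold with normal bundle $\nu$, then $\sigma$ and $\sigma\odot\mathrm{Bott}(\nu\otimes\mathbb C)$ have the same index.

Let $W\subset C\subset M$ be invariant, with $W$ open and $C$ closed. Multiplication by $\sigma\in K^i_G(T_GM|_C)$ is an element of $KK_i^G(C_0(W),C_0(T_GM))$. Given $\Delta\in K^0(C_0(T_GM)\rtimes G)$, descent and the Kasparov product define
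$$\sigma\cap\Delta\in K^i(C_0(W)\rtimes G).$$

**Lemma 2.** There is a class $\Delta$ whose pairing with $K_G^*(T_GM\times Y)$ is $\mathrm{ind}^G$, and such that, for $\sigma\in K_G^0(T_GM)$, the class $\sigma\cap\Delta$ is that of the Fredholm module of an operator with symbol $\sigma$.

*Proof.* Let $\Psi$ be the norm closure of the classical pseudodifferential operators of order zero on $L^2(M)$. Let $S$ be the set of unit covectors in $T_GM$, and let $\mathcal J$ be the kernel of the symbol map $s:\Psi\to C(S)$.

As a closed left ideal, $\mathcal J$ is generated by the compact operators and the operators $BX$, where $B$ is a fixed elliptic operator of order $-1$ and $X$ is a generating vector field. The product of $BX$ with convolution by a smooth function on $G$ is compact. We therefore get a homomorphism $\varpi:\mathcal J\rtimes G\to\mathcal K(L^2M)$.

Consider the mapping cone
$$\mathcal C=\{(P,g)\in\Psi\oplus C_0([0,\infty),C(S)):g(0)=s(P)\}.$$
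Polar coordinates give a homomorphism $q:C_0(T_GM)\to\mathcal C$, whose first component is restriction to the zero section. Let $e:\mathcal J\to\mathcal C$ be $P\mapsto(P,0)$. Then $e\rtimes G$ is a KK-equivalence, because the quotient is nuclear and contractible. Put
$$\Delta=[q\rtimes G]\otimes[e\rtimes G]^{-1}\otimes[\varpi].$$

Represent $\sigma$ by a graded bundle $E$ and an invariant odd self-adjoint endomorphism $F$ of $\mathcal E=C(M,E)\otimes_{C(M)}\Psi$ with $s(F)^2=1$. Then $q_*\sigma\in KK^G(C(M),\mathcal C)$ is represented on $\mathcal E\otimes_\Psi\mathcal C$ by the operator $(0,\frac t{1+t}s(F))$. This is a compact perturbation of $F\otimes1$.

The operators $F^2-1$ and $[F,f]$, for $f\in C(M)$, have entries in $\mathcal J$. Hence $q_*\sigma=e_*[\mathcal E\mathcal J,F]$, and so $\sigma\cap\Delta=[L^2(M,E),F]$. The same argument with coefficients in $C(Y)$, followed by passage to invariant sections, identifies the pairing with $\mathrm{ind}^G$. ∎

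For closed $N=M$ we put $\alpha(\sigma)=\sigma\cap\Delta$ in both degrees. If $N$ has boundary, let $M$ be its double and $p:M\to N$ the folding map. We extend $\sigma$ by zero and put $\alpha(\sigma)=p_*(\sigma\cap\Delta)$. In both cases $\langle\alpha(\sigma),a\rangle=\mathrm{ind}^G(\sigma a)$.

### 2.3. A linear pairing

For a real representation $V$ of a compact Lie group $H$, and $\sigma,a\in K_H^i(V)$, put
$$b(\sigma,a)=[\mathrm{Bott}^{-1}(a\times\sigma)]^H.$$

**Lemma 3.** The group $K^i_H(V)$ is free and has two bases that are dual to each other under $b$.

*Proof.* By Bott periodicity in its Clifford form ([K1, §5], [Kar]), $K^0_H(V)$ is the Grothendieck group of finite-dimensional graded equivariant $\mathrm{Cl}(V)$-modules, modulo those admitting an odd automorphism. It is thus free on the simple modules with no odd automorphism, taken up to parity shift.

External products are graded tensor products, and the Bott class is the bimodule $\mathrm{Cl}(V)$. So $b(E',E)$ is the graded dimension of the space of equivariant module maps from the dual of $E$ to $E'$. Schur's lemma gives the dual bases. For $i=1$, replace $V$ by $V\oplus\mathbb R$. ∎

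## 3. Windows

A *bound* on a $G$-manifold $M$ is an invariant real function $\omega(x,\lambda)$, defined for $\lambda\in\mathfrak g_x$, which is locally constant in $x$ on each $M^\lambda$.

Let $X$ be a locally closed invariant subset of $M$ or $T^*M$, and pull $\omega$ back to $X$. Call a representation of the stabilizer $G_y$ of $y\in X$ *allowed* if its $\lambda$-weights are at most $\omega(y,\lambda)$ for every $\lambda\in\mathfrak g_y$. Put
$$A(X)=C_0\big(X,\mathcal K(L^2G\otimes\ell^2)\big)^G\cong(C_0(X)\rtimes G)\otimes\mathcal K,$$
so that $K_*(A(X))=K_G^*(X)$. Let $A_\omega(X)$ be the closed ideal of those $a$ for which each $a(y)$ vanishes on the $G_y$-isotypic components that are not allowed. Write
$$K_G^*(X)_\omega=K_*(A_\omega(X)).$$

If $y'$ lies in a small slice at $y$, then $G_{y'}\subset G_y$ and $\omega(y',\lambda)=\omega(y,\lambda)$ for $\lambda\in\mathfrak g_{y'}$. Indeed, $\lambda$ fixes the short geodesic between the images of the two points in $M$. So allowed representations restrict to allowed representations.

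An element of $A_\omega(Gy)$ therefore extends to $A_\omega(X)$: make it constant on a slice and cut it off. By partitions of unity, $A_\omega(X)\to A_\omega(X')$ is onto for every closed invariant $X'\subset X$. Its kernel is $A_\omega(X\setminus X')$. Thus the groups $K_G^*(\cdot)_\omega$ have six-term and Mayer–Vietoris sequences, and they are continuous under decreasing intersections of closed sets.

The definition also gives the following property.

**(W)** Let $X'\subset X$ be closed, $Z_\lambda$-invariant and fixed by $\lambda$. A class coming from $K_G^*(X)_\omega$ restricts to a class in $K^*_{Z_\lambda}(X')$ whose $\lambda$-weights lie between the locally constant functions $-\omega(\cdot,-\lambda)$ and $\omega(\cdot,\lambda)$.

### The bounds we use

For a real representation $E$, let $n_E(\lambda)$ be half the sum of the positive $\lambda$-weights of $E\otimes\mathbb C$. Define
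$$\eta(x,\lambda)=n_{T_xM}(\lambda)-n_{\mathfrak g}(\lambda).$$
This function is even and positively homogeneous in $\lambda$, and $|\eta(x,\lambda)|\le c|\lambda|$ for a constant $c$. It is unchanged when $(H,X)$ is replaced by $(G,G\times_HX)$. In particular, if $H=G_x$ and $V$ is the slice at $x$, then $\eta(x,\cdot)=n_V-n_{\mathfrak h}$.

For $r\ge0$, **the subscript $r$ refers to the bound $\eta(x,\lambda)+r|\lambda|$.** Every irreducible representation of a stabilizer is allowed for large $r$. So $\bigcup_rA_r(X)$ is dense in $A(X)$, and
$$K_G^*(X)=\varinjlim_rK_G^*(X)_r.\tag{3}$$

For a compact manifold $N$, the group $K_G^*(N)_r$ is finitely generated. To see this, use a finite $G$-CW structure [Il]. On an open cell $G/H\times\mathbb R^k$ the bound is independent of the second coordinate, and it allows only finitely many irreducible representations of $H$.

For $\beta\in\mathfrak g$, define a bound on the $Z_\beta$-manifold $M^\beta$ by
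$$\omega^\beta(x,\lambda)=\langle\beta,\lambda\rangle+\frac{d}{dt}\Big|_{t=0^+}\eta(x,\beta+t\lambda),$$
and put $B_\beta(C)=K^*_{Z_\beta}(C^\beta)_{\omega^\beta}$. We have $\omega^\beta(x,\pm\beta)=\pm(|\beta|^2+\eta(x,\beta))$. By (W),
$$\text{classes coming from }B_\beta(C)\text{ have }\beta\text{-weight }|\beta|^2+\eta(\cdot,\beta).\tag{4}$$

### A local-to-global principle

Given a closed invariant $C\subset M$ and an invariant continuous function $f$ on $M$, put $C_\pm=C\cap\{\pm f\ge0\}$ and $C_0=C_+\cap C_-$. A *theory* is a contravariant functor $h$ from closed invariant subsets to $\mathbb Z/2$-graded groups which vanishes on $\emptyset$, is continuous under decreasing intersections, and has exact sequences
$$\cdots\to h(C)\to h(C_+)\oplus h(C_-)\to h(C_0)\xrightarrow{\delta}h(C)\to\cdots.$$

For the K-groups above, $\delta$ has the usual description. Extend a class to $C\cap\{0\le f\le\epsilon\}$, multiply by $f^*u$, where $u$ generates $K^1((0,\epsilon))$, and extend by zero. On algebras, this operation is induced by $g\otimes a\mapsto g(f)a$.

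**Lemma 4.** Let $\Phi:h\to h'$ be a natural transformation of theories that commutes with $\delta$. If $\Phi$ is bijective on every orbit, then it is bijective on every closed invariant set.

*Proof.* Finitely many invariant functions separate the orbits. By induction on their number, it suffices to prove bijectivity on $C$ assuming it on all level sets of one function $f$ in $C$. Write $C_I=C\cap f^{-1}(I)$ for a closed interval $I$.

Let $x'\in h'(C)$. By continuity and compactness, $x'$ is in the image of $\Phi$ over each interval of some finite partition. Suppose $x'=\Phi y_j$ over adjacent intervals $I_1,I_2$. Then $y_1,y_2$ agree on the common level, so they come from a class $y$ over $I_1\cup I_2$. There $x'-\Phi y=\delta w'=\Phi\delta w$, for classes $w'=\Phi w$ on that level. Repeating this step proves surjectivity on $C$, and likewise on every $C_I$.

Now let $\Phi x=0$. Then $x$ vanishes over each interval of some partition. If it vanishes over adjacent intervals $I_1,I_2$, then $x=\delta w$ over their union, with $\delta\Phi w=0$. By exactness and surjectivity, $\Phi w$ is the restriction of $\Phi z_1-\Phi z_2$, with $z_j\in h(C_{I_j})$. Hence $w$ is the restriction of $z_1-z_2$, and $\delta w=0$. Repeating this step gives $x=0$. ∎

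## 4. A decomposition of equivariant K-theory

We begin with a single orbit. Let $V$ be a real representation of a compact Lie group $H$, and consider the bounds at $0\in V$. Write $R(H)_r$ and $B_\beta\subset R(Z_\beta)$ for the spans of the allowed irreducible representations. Centralizers are taken in $H$. At this point,
$$I_\beta(a)=\mathrm{Ind}(a\,\Lambda(\nu^*)),\qquad\nu=V/V^\beta.$$

**Lemma 5.** The map $R(H)_r\oplus\bigoplus_\beta B_\beta\to R(H)$, given by the inclusion and the maps $I_\beta$, is bijective. Here $\beta$ runs over representatives of the $H$-orbits in $\mathfrak h$ with $|\beta|>r$.

*Proof.* Choose a maximal torus of the identity component $H^0$ and positive roots, with half sum $\rho$. Identify $\mathfrak t$ with its dual. Let
$$\Pi=\sum_a[-a/2,a/2],$$
where $a$ runs over one member of each pair $\pm a$ of nonzero weights of $V\otimes\mathbb C$, with multiplicity. This polytope is Weyl invariant, and its support function is $n_V$.

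For a weight $\chi$, write $\chi+\rho=z+\beta(\chi)$, where $z$ is the point of $\Pi$ nearest to $\chi+\rho$. Equivalently, $z$ maximizes $\langle\beta(\chi),\cdot\rangle$ on $\Pi$. Define the *height* of an irreducible representation $\pi$ of $H$ to be $|\beta(\chi)|$, for any highest weight $\chi$ of $\pi|_{H^0}$. The choice does not matter, since these weights are conjugate under isometries preserving $\rho$ and $\Pi$.

The representation $\pi$ lies in $R(H)_r$ if and only if $\langle\chi+\rho,\lambda\rangle\le n_V(\lambda)+r|\lambda|$ for all dominant $\lambda$. Since $\chi+\rho$ is dominant, this is equivalent to the same inequality for all $\lambda\in\mathfrak t$. So $R(H)_r$ is spanned by the irreducible representations of height at most $r$.

*Step 1: the allowed representations of $Z_\beta$.* If $z$ maximizes $\langle\beta,\cdot\rangle$ on $\Pi$, comparison with its reflections gives
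$$\langle z,\gamma\rangle\langle\beta,\gamma\rangle\ge0\quad\text{for every root }\gamma.\tag{5}$$
In particular $\beta(\chi)$ is dominant when $\chi$ is, because $\chi+\rho$ is strictly dominant.

Fix a dominant $\beta$ and put $Z=Z_\beta$. Let $F$ be the face of $\Pi$ on which $\langle\beta,\cdot\rangle$ is maximal. If $\lambda\in\mathfrak t$ is dominant for $\mathfrak z$, then $\beta+t\lambda$ is dominant for small $t>0$. Hence
$$\omega^\beta(0,\lambda)=\langle\beta-\rho,\lambda\rangle+\max_F\langle\cdot,\lambda\rangle.$$
Let $\chi$ be a highest weight of a representation of $Z$. The vector $\chi+\rho-\beta$ is dominant for $\mathfrak z$, and $F$ is invariant under the Weyl group of $\mathfrak z$. So the representation is allowed if and only if $\chi+\rho-\beta\in F$ for all its highest weights. This says that $\beta(\chi)=\beta$.

Any such $\chi$ is dominant for $H^0$. Indeed, (5) gives $\langle\chi+\rho,\gamma\rangle>0$ whenever $\langle\beta,\gamma\rangle>0$.

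*Step 2: leading terms.* Put $H'=H^0Z$, so that $H'/Z=H^0/Z^0$. Consider the representations of $Z$, and those of $H'$, all of whose highest weights satisfy $\beta(\chi)=\beta$. Taking holomorphic sections over $H'/Z$ is an equivalence from the first class to the second. Its inverse takes coinvariants under the root vectors negative on $\beta$. To check this, restrict the two natural adjunction maps to the identity components and apply the Borel–Weil theorem. There is no higher cohomology.

Given an irreducible representation of $H$, group its $H^0$-isotypic components according to the $H^0$-orbit of $\beta(\chi)$. The group $H$ permutes these summands transitively, and the stabilizer of the summand indexed by $\beta$ is $H'$. By Clifford theory, $\pi'\mapsto\mathrm{Ind}\,\pi'$ is therefore a bijection from the allowed irreducible representations of the groups $Z_\beta$, with $\beta$ taken up to $H$-conjugacy, onto the irreducible representations of $H$. The height of $\mathrm{Ind}\,\pi'$ is $|\beta|$.

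*Step 3: the other terms have smaller height.* Let $\pi'$ be allowed and $k\ge1$. A highest weight of $\pi'\otimes\wedge^k\nu^*$ has the form $\chi-s$. Here $\chi+\rho=z+\beta$ with $z\in F$, and $s$ is the sum of a nonempty sublist of the weights of $\nu$. Thus $\langle\beta,s\rangle>0$.

Every weight of $\nu$ occurs in $z$ with coefficient $1/2$. Hence $z-(1-t)s\in\Pi$ for $0\le t\le1$, and
$$\mathrm{dist}(\chi-s+\rho,\Pi)\le|\beta-ts|<|\beta|$$
for small $t>0$. By Bott's theorem, applied on each component of $H/Z$, every constituent of every cohomology group of $\pi'\otimes\wedge^k\nu^*$ has height less than $|\beta|$.

So $I_\beta\pi'$ equals $\mathrm{Ind}\,\pi'$ plus terms of smaller height. Only finitely many irreducible representations have height below a given number. The lemma follows by triangularity. ∎

**Theorem 6.** For every closed invariant $C\subset M$ and every $r\ge0$, the natural map and the maps $I_\beta$ give an isomorphism
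$$K_G^*(C)_r\oplus\bigoplus_{\beta\in\mathfrak g/G,\ |\beta|>r}B_\beta(C)\ \xrightarrow{\ \sim\ }\ K_G^*(C).$$
The same holds, with compact supports, for a real representation $V$ in place of $C$.

*Proof.* Both sides are theories. The map commutes with restriction and with multiplication by $f^*u$, hence with $\delta$. On an orbit with stabilizer $H$ and slice $V$, Lemma 1 identifies it with the map of Lemma 5, and the odd groups vanish. Lemma 4 proves the first statement.

For the second, apply the first to the sphere $S^V=V\cup\{\infty\}$ and to its closed subset $\{\infty\}$. The bounds at every point of $S^V$ are restrictions of those at $\infty$. An allowed representation at $\infty$ therefore gives a constant bundle that is allowed everywhere. So restriction to $\infty$ is split surjective on every summand, and we pass to kernels. ∎

## 5. The index of an induced class

**Proposition 7.** Let $\sigma\in K_G^*(T_GM)$, $\lambda\in\mathfrak g$, $Z=Z_\lambda$ and $a\in K^*_Z(M^\lambda\times Y)$.

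1. There is a finite set of real numbers, depending only on $\sigma$ and $\lambda$, such that $\mathrm{ind}^G(\sigma\cdot I_\lambda a)=0$ if the weights of $a$ avoid it.
2. If $\sigma$ comes from $K^*_G(T_GM)_r$ and the weights of $a$ exceed $\eta(\cdot,\lambda)+r|\lambda|$, then $\mathrm{ind}^G(\sigma\cdot I_\lambda a)=0$.

*Proof.* By Lemma 1 and (I2), we may replace $(G,M)$ by $(U(n),U(n)\times_GM)$. So assume $G=U(n)$.

Let $\mu:T^*M\to\mathfrak g^*$ be the moment map. It sends $\lambda$-fixed covectors into $\mathfrak z^*$, so $T_ZM^\lambda\subset T_GM$. We will construct $\sigma_\lambda\in K_Z^*(T_ZM^\lambda)$ such that
$$\mathrm{ind}^G(\sigma\cdot I_\lambda a)=\mathrm{ind}^Z(\sigma_\lambda a),\qquad\Lambda(\nu)\,\sigma_\lambda=\Lambda(\mathfrak g/\mathfrak z)\,\sigma|_{T_ZM^\lambda}.\tag{6}$$
The two steps follow the reduction procedures of [A, Lecture 4] and [P1, P2].

*From $G$ to $Z$.* The set $T_GM$ is the zero set of $\mu:T_ZM\to(\mathfrak g/\mathfrak z)^*$. Given $y\in K_G^*(T_GM\times Y)$, extend it to $\{|\mu|\le\epsilon\}$. Multiply by the pullback under $-\mu$ of the Dolbeault symbol at the base point of $G/Z$. This defines $\kappa(y)\in K^*_Z(T_ZM\times Y)$.

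The map $\kappa$ is $K_G^*(M\times Y)$-linear, and $\kappa(y)$ restricts to $\Lambda(\mathfrak g/\mathfrak z)y$ on $T_GM\times Y$. Under $M\times G/Z=G\times_ZM$, the class $\kappa(y)$ is the product of $y$ with the Dolbeault symbol of $G/Z$. Hence (I2) and (I3) give
$$\mathrm{ind}^G(y\cdot\mathrm{Ind}\,c)=\mathrm{ind}^Z(\kappa(y)c),\qquad c\in R(Z).$$
Since $G=U(n)$, the flag bundle theorem [S] shows that $R(Z)$ generates $K_Z^*(M\times Y)$ over $K_G^*(M\times Y)$. Therefore
$$\mathrm{ind}^G(\sigma\cdot\mathrm{Ind}\,c)=\mathrm{ind}^Z(\kappa(\sigma)c)\quad\text{for all }c\in K^*_Z(M\times Y).$$

*From $M$ to $M^\lambda$.* Identify a tube around $M^\lambda$ with a neighbourhood of the zero section of $\nu$. Using an invariant connection, write covectors as $(\xi,v,\zeta)$, where $\xi\in T^*M^\lambda$, $v\in\nu$ is the position, and $\zeta\in\nu$ is the normal covector. The Thom isomorphism defines $\sigma_\lambda$ by
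$$\kappa(\sigma)|_{v=0}=\sigma_\lambda(\xi)\,\tau_{\bar\nu}(\zeta).$$
Setting $\zeta=0$ gives the second identity in (6).

Represent $\sigma_\lambda$ by a symbol on $T^*M^\lambda$. Then $\sigma_\lambda(\xi)\tau_{\bar\nu}(\zeta)$ has compact support on the part of $T_ZM$ over a closed tube, because $(\xi,v,0)\in T_ZM$ if and only if $\xi\in T_ZM^\lambda$. By continuity, it equals $\kappa(\sigma)$ over a sufficiently thin closed tube. By (1),
$$\kappa(\sigma)\cdot i_*a=(\sigma_\lambda a)\,\tau_\nu(v)\tau_{\bar\nu}(\zeta)=(\sigma_\lambda a)\odot\mathrm{Bott}(\nu\otimes\mathbb C).$$
Now (I4) gives the first identity in (6).

*Weights.* A symbol on $M^\lambda$ of nonzero $\lambda$-weight has $\mathrm{ind}^Z=0$, since its bundles have no nonzero invariant sections. The class $\sigma_\lambda$ has finitely many weights. This proves part 1.

Both $\Lambda(\nu)$ and $\Lambda(\mathfrak g/\mathfrak z)$ equal $1$ plus terms of positive weight. By (6), the classes $\sigma_\lambda$ and $\sigma|_{T_ZM^\lambda}$ have the same lowest weight over each component of $M^\lambda$. Under the hypothesis of part 2, this weight is at least $-\eta(\cdot,\lambda)-r|\lambda|$, by (W). All weights of $\sigma_\lambda a$ are then positive, which proves part 2. ∎

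## 6. Each window satisfies Poincaré duality

**Lemma 8.** For a real representation $V$ of $H$, the pairing $b$ is perfect on $K_H^i(V)_r$.

*Proof.* By Theorem 6, $K^i_H(V)=K_r\oplus L$, where $K_r=K^i_H(V)_r$ and $L$ is the sum of the images of the $B_\beta(V)$ with $|\beta|>r$. The group $K_r$ is free by Lemma 3. It is finitely generated because it is a summand of $K^i_H(S^V)_r$.

Let $\sigma\in K_r$ and $a\in B_\beta(V)$, with $|\beta|>r$. Put $Z=Z_\beta$ and $\nu=V/V^\beta$. In $K_Z^*(V)$, write $\sigma=\tau_{\bar\nu}\sigma'$ with $\sigma'\in K_Z^*(V^\beta)$. By (1) and (2),
$$b(\sigma,I_\beta a)=\big[\Lambda(\mathfrak h/\mathfrak z)\,\mathrm{Bott}^{-1}(a\times\sigma')\big]^Z.$$
We have $\Lambda(\nu)\sigma'=\sigma|_{V^\beta}$, so by (W) the $\beta$-weights of $\sigma'$ are at least $-\eta(0,\beta)-r|\beta|$. By (4), all weights inside the bracket are at least $|\beta|^2-r|\beta|>0$. Thus $b(K_r,L)=0$.

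Exchanging the factors of $V\times V$ multiplies the Bott class by $\pm\det V$, which has weight zero. So the same calculation gives $b(L,K_r)=0$.

It follows from Lemma 3 that $b$ is nondegenerate on $K_r$. Let $\ell:K_r\to\mathbb Z$ be a homomorphism, and extend it by zero on $L$. The group $K_r$ lies in the span of finitely many basis vectors. By Lemma 3, some $\sigma\in K^i_H(V)$ therefore satisfies $b(\sigma,\cdot)=\ell$ on $K_r$. The $K_r$-component of $\sigma$ has the same property. ∎

For closed invariant $C\subset M$, put
$$s_r(C)=K_G^*(T_GM|_C)_r,\qquad h_r(C)=\varinjlim_{W\supset C}K^*(A_r(W)),$$
where $W$ runs over invariant open neighbourhoods. Define $\alpha_r:s_r(C)\to h_r(C)$ as follows. Extend a class over a closed neighbourhood of $C$, cap its image in $K_G^*$ with $\Delta$, and restrict to the ideal $A_r(W)$.

**Theorem 9.** The map $\alpha_r$ is an isomorphism for every $C$ and every $r\ge0$.

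*Proof.* Both $s_r$ and $h_r$ are theories. For $h_r$, take the direct limit of the Mayer–Vietoris sequences of the sets $W_\pm=W\cap\{\pm f>-\epsilon\}$. Their connecting maps are induced by the homomorphisms
$$C_0((0,\epsilon))\otimes A_r(W)\to A_r(W_+\cap W_-),\qquad g\otimes a\mapsto g(f)a.$$
Both $\alpha_r(\delta\sigma)$ and $\delta(\alpha_r\sigma)$ are thus obtained from $\sigma\times u$ and $\Delta$ through the same multiplication homomorphism $c\otimes g\otimes a\mapsto c\,g(f)\,a$, with values in $C_0(T_GM)$. So $\alpha_r$ commutes with $\delta$.

By Lemma 4, it remains to treat an orbit $C$, with stabilizer $H$ and slice $V$. Here $T_GM|_C=G\times_HV^*$, so $s_r(C)=K_H^*(V)_r$. Inclusions of concentric open tubes induce homotopy equivalences of the algebras $A_r$. The K-groups of these algebras are $K_H^*(V)_r$, which are free. The UCT gives
$$h_r(C)=\mathrm{Hom}(K_H^*(V)_r,\mathbb Z).$$

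Extend $\sigma\in s_r(C)$ over a closed tube by pulling back along $(v,\xi)\mapsto\xi$. Its product with $a\in K_H^*(V)$ is the restriction of $a\times\sigma\in K_H^*(T^*V)$ to $T_HV$. By (I1), (I2) and (I4), the index of this product is $b(\sigma,a)$. Lemma 8 completes the proof. ∎

## 7. Proofs of the main theorems

### Proof of Theorem A

**Step 1: duality on $N$.** We claim that $\alpha$ induces isomorphisms
$$S_r:=K_G^*(T_GU)_r\ \xrightarrow{\ \sim\ }\ H_r:=K^*(A_r(N)).\tag{7}$$
For closed $N$ this is Theorem 9.

Otherwise let $M$ be the double. The folding map $p$ preserves stabilizers and $\eta$, so it splits the surjection $A_r(M)\to A_r(N)$. Hence $K^*(A_r(M))\to K^*(A_r(M\setminus N))$ is onto, and $p_*$ identifies its kernel with $H_r$. A collar identifies its target with $h_r(M\setminus U)$.

By Theorem 9, the map $s_r(M)\to s_r(M\setminus U)$ is therefore onto in both degrees, with kernel isomorphic to $H_r$. By the six-term sequence, this kernel is $S_r$. This proves (7).

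**Step 2: part 3 and injectivity.** Write $A_n=A_n(N)$ for integers $n\ge0$, and $A_{-1}=0$. Put $Q_n^i=K_i(A_n/A_{n-1})$. By Theorem 6, each map $K_*(A_{n-1})\to K_*(A_n)$ is split injective. So the $Q^i_n$ are finitely generated, and (3) gives $K_G^i(N)\cong\bigoplus Q^i_n$.

The composite $S_{n-1}\to S_n\cong H_n\to H_{n-1}$ is the isomorphism (7). Consequently $H_n\to H_{n-1}$ is onto, and
$$S_n=S_{n-1}\oplus D_n,\qquad D_n=\ker(H_n\to H_{n-1})=K^*(A_n/A_{n-1}).$$
The UCT gives the stated form of $D_n$. By (3) and the Milnor sequence,
$$K_G^*(T_GU)=\varinjlim S_n=\bigoplus D_n,\qquad K^*(C(N)\rtimes G)=\varprojlim H_n=\prod D_n,$$
and $\alpha$ is the inclusion. This proves part 3 and the injectivity in part 1.

**Step 3: index classes have finite type.** Every class on $N^\lambda\times Y$ extends by $p^*$ to $M^\lambda\times Y$ with the same weights. Proposition 7(1) thus shows that $\alpha(\sigma)$ has finite type. Proposition 7(2) and (4) also give
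$$\langle\alpha(\sigma),I_\beta B_\beta(N\times Y)\rangle=0\qquad\text{for }\sigma\in S_r,\ |\beta|>r.\tag{8}$$

**Step 4: finite type is uniform in $\lambda$.** Let $x$ have finite type. We show that there is an $r$ such that
$$\langle x,I_\beta B_\beta(N\times Y)\rangle=0\qquad\text{for all }Y\text{ and all }|\beta|>r.\tag{9}$$

We may take $\beta$ in the Lie algebra $\mathfrak t$ of a maximal torus. Embed $M$ equivariantly in a faithful unitary representation. Its weights and their differences define a finite rational hyperplane arrangement in $\mathfrak t$.

On a relatively open face of this arrangement, the eigenspaces of $\lambda$ are constant, as are the signs and the order of its weights. So $Z_\lambda$, $M^\lambda$, the complex structures and $I_\lambda$ are constant on the face. The face spans the Lie algebra of a torus $T'$, which is central in $Z_\lambda$ and acts trivially on $M^\lambda$.

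Choose $\lambda$ in the face generating a dense subgroup of $T'$. Distinct characters of $T'$ then have distinct $\lambda$-weights. Hence $\langle x,I_\lambda(\cdot)\rangle$ vanishes outside a finite set of characters of $T'$, independent of $Y$.

For $\beta$ in this face, (4) shows that a character $w$ occurring in a class from $B_\beta(N\times Y)$ satisfies $\langle w,\beta\rangle\ge|\beta|^2-c|\beta|$. Thus $|w|\ge|\beta|-c$, and $w$ avoids the finite set once $|\beta|$ is large. There are finitely many faces, so (9) follows. The same argument, with $Y$ a point, applies to a homomorphism of finite type.

**Step 5: the image.** Let $x$ have finite type, and choose $r$ as in (9). By (7), there is $\sigma\in S_r$ such that $x'=x-\alpha(\sigma)$ restricts to zero on $A_r(N)$. By (8), (9) and Theorem 6 for $N\times Y\subset M\times Y$, the class $x'$ pairs trivially with $K^*_G(N\times Y)$ for every $Y$.

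Since $K_*(A_n)$ is finitely generated, the UCT shows that a nonzero element of $K^*(A_n)$ is detected by its pairing with integral or mod $k$ K-theory for some $k$. A Moore space is a retract of a closed manifold, namely the double of a regular neighbourhood in Euclidean space. So all these pairings are among those with $K_*(A_n\otimes C(Y))$. Hence $x'$ restricts to zero on each $A_n$, and $x'=0$ by Step 2. This completes part 1.

For part 2, let $f:K_G^i(N)\to\mathbb Z$ have finite type, and choose $r$ as in Step 4. By the UCT and (7), some $\sigma\in S_r$ induces $f$ on $K^i_G(N)_r$. By (8), (9) and Theorem 6, it induces $f$ on all of $K^i_G(N)$.

If $\sigma\in S_r$ induces the zero homomorphism, then (7) sends it into the finite group $\mathrm{Ext}(K_{i+1}(A_r(N)),\mathbb Z)$. So $\sigma$ is torsion. Conversely, torsion classes induce zero. ∎

### Proof of Theorem B

Take for $N$ the unit ball of $V$. Then $K_G^0(N)=R(G)$ is free and $K_G^1(N)=0$. By Theorem A(3), $K_G^1(T_GV)=0$ and $K_G^0(T_GV)$ is free. On the ball, $I_\lambda(a)=\mathrm{Ind}(a\,\Lambda((V/V^\lambda)^*))$. Now apply Theorem A(2). ∎

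### The range for connected groups

Suppose $G$ is connected, with maximal torus $T$. The formula $m(\chi)=f(\mathrm{Ind}_T^Ge^\chi)$ identifies homomorphisms $f:R(G)\to\mathbb Z$ with integer functions $m$ on the weight lattice such that
$$m(w(\chi+\rho)-\rho)=\mathrm{sgn}(w)\,m(\chi)$$
for all $w$ in the Weyl group. Put $\nabla_am(\chi)=m(\chi)-m(\chi-a)$. Let $\mathcal X$ list one member of each pair $\pm a$ of nonzero weights of $V\otimes\mathbb C$.

For dominant $\lambda$, holomorphic induction $R(T)\to R(Z_\lambda)$ is onto and preserves $\lambda$-weights. Its composite with $f\circ I_\lambda$ is, up to sign and translation, the function $\prod_{a\in\mathcal X\setminus\lambda^\perp}\nabla_am$. Taking $\lambda$ generic in $\mathfrak r^\perp$ in one direction, and $\mathfrak r=\mathrm{span}(\mathcal X\cap\lambda^\perp)$ in the other, Theorem B becomes the following statement.

> An anti-invariant function $m$ comes from a transversally elliptic symbol on $V$ if and only if, for every subspace $\mathfrak r$ spanned by a sublist of $\mathcal X$, the function $\prod_{a\in\mathcal X\setminus\mathfrak r}\nabla_am$ is supported on finitely many translates of $\mathfrak r$. The symbol class is then unique.

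For a torus this is the theorem of [DPV]. For $SU(2)$ acting on $\mathbb R^3$, it says that the multiplicities of $\mathrm{Sym}^n\mathbb C^2$ in indices are exactly the eventually 2-periodic integer sequences.
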